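\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\G}{{\mathcal G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Edges in difference graphs of $S$-units]{The number of edges in difference graphs of $S$-units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11D61, 05C35, 11B30, 11G50, 52C17}

\keywords{Arithmetic graphs, $S$-units, groups of finite rank, prime factors of sums, contact graphs}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a multiplicative group of rank $r$ in a field of characteristic $0$, for instance a group of $S$-units. The difference graph of a set of $n$ elements joins two of them when their difference lies in $\Gamma$. The bounds for its number of edges which come from unit equations are trivial once $r$ exceeds a constant multiple of $\log n$.

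We prove that there are at most $n^{2-c/\log(r+2)}$ edges, where $c>0$ is absolute. Hence the edge density tends to $0$ whenever $r=n^{o(1)}$, and this range cannot be enlarged. It follows that any fixed positive proportion of the sums $a+b$, or of the numbers $ab+1$, formed from two sets of $n$ positive integers involves at least a power of $n$ distinct primes. We also show that for the $S$-units of a number field, with $S$ fixed, the maximal number of edges has the exact order $n(\log n)^r$.

The main theorem is deduced from a structure theorem for packings of congruent balls with many contacts.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of characteristic $0$, and let $\Gamma$ be a subgroup of $K^*$ of finite rank $r=\dim_\Q\Gamma\otimes\Q$. If $-1\in\Gamma$ and $A\subset K$ is finite, the {\sl difference graph} $\G(A,\Gamma)$ has vertex set $A$, and its edges are the pairs $\{a,b\}$ with
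$$a-b\in\Gamma .$$
The basic example is the group $\Z_S^*$ of rational $S$-units, where $S$ is a set of $r$ primes; then we write $\G_S(A)$. These graphs are due to Gy\H{o}ry, who applied them to irreducibility problems, decomposable form equations and discriminants, see \cite{G80,G08}.

Gy\H{o}ry, Hajdu and Tijdeman \cite{GHT} call a graph {\sl representable with} $S$ if it is isomorphic to $\G_S(A)$ for a set $A$ of $S$-integers. They proved that each finite graph is representable with a suitable $S$. They also showed that $K_{m,n}$ with $m,n>1$ is not representable with $S$ when $m+n>3\cdot2^{16(|S|+2)}$. This leads to the question of how many primes a graph requires, or conversely how many edges a given number of primes can produce.

For fixed $S$, Ruzsa \cite{Ru} proved that a graph $\G_S(A)$ of order $n$ has $O_{\varepsilon,S}(n^{1+\varepsilon})$ edges. Roche-Newton and Zhelezov \cite[Lemma 2.1]{RZ}, adapting an argument of Schwartz, Solymosi and de Zeeuw \cite{SSZ}, obtained $O_\varepsilon(n^{1+\varepsilon})$ for all $\Gamma\subset\C^*$ of rank at most $c(\varepsilon)\log n$. This approach counts solutions of unit equations. The available counts are exponential in $r$, so it gives nothing when $r/\log n$ is large. For general groups and sufficiently many unknowns the exponential dependence is unavoidable, by work of Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}.

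The same logarithm appears in an older problem. Erd\H{o}s and Tur\'an \cite{ET} showed that the pairwise sums of $n$ positive integers have together $\gg\log n$ prime factors. Gy\H{o}ry, Stewart and Tijdeman \cite{GST} extended this to sums from two sets, and Gy\H{o}ry, S\'ark\"ozy and Stewart \cite{GSS} to the numbers $ab+1$. In 2026 the bound of Erd\H{o}s and Tur\'an was raised to a power of $n$ by the AI system GPT-6 Astra; see the report of Adamczewski and Bloom \cite[Problem 126]{AB}. That result is about the product over {\sl all} pairs. One cannot reach a positive proportion of the pairs by passing to complete or complete bipartite subgraphs, because a graph of density $1/2$ need not contain $K_{t,t}$ with $t>3\log n$.

In this paper we obtain a nontrivial bound for the number of edges in the whole range where one exists. The results are stated in Sections \ref{s2}--\ref{s4}. In Section \ref{s2} we bound the number of edges by $n^{2-c/\log(r+2)}$, uniformly in $K$, $\Gamma$ and $A$. This is $o(n^2)$ for $r=n^{o(1)}$, while $n^\varepsilon$ primes already produce graphs of positive density. We apply the bound to representability and to the problem of Erd\H{o}s and Tur\'an. Section \ref{s3} contains the geometric theorem behind it. In Section \ref{s4} we determine the true order of magnitude in Ruzsa's theorem, over every number field. The corresponding proofs are given in Sections \ref{p2}--\ref{p4}.

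Potential theory and the product formula turn a difference graph into a graph of contacts between congruent balls. The main new step shows that a dense contact graph has a large part which is close to a regular simplex. In arithmetic terms this gives a subconfiguration of much smaller height, and we conclude by descent. The count of solutions of unit equations is needed only to dispose of ranks $r\ll\log n$.

\section{Groups of large rank}
\label{s2}

All graphs are finite and simple, and $e(G)$ is the number of edges of $G$. Constants implied by $\ll$ are absolute unless a dependence is indicated.

Our argument uses differences only through the cross-ratios
$$
(x,x';y,y')=\frac{(x-y)(x'-y')}{(x-y')(x'-y)} .
$$
We call a graph whose vertices are distinct points of $\PP^1(K)$ a {\sl $\Gamma$-graph} if $(x,x';y,y')\in\Gamma$ whenever $x$ and $x'$ are both adjacent to $y$ and to $y'$. Every difference graph $\G(A,\Gamma)$ is a $\Gamma$-graph. The property passes to subgraphs and is preserved by M\"obius transformations.

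\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $K$ be a field of characteristic $0$ and $\Gamma$ a subgroup of $K^*$ of rank at most $r$. Then every $\Gamma$-graph $G$ of order $n$ satisfies
$$
e(G)\le n^{2-c/\log(r+2)} .
$$
\end{theorem}

With $u=\log n/\log(r+2)$ the bound reads $e^{-cu}n^2$. For comparison, fix $u\geq1$, let $A=\{1,\dots,n\}$ and let $S$ consist of the primes up to $n^{1/u}$. Then $\G_S(A)$ has asymptotically $\varrho(u)n^2/2$ edges, where $\varrho$ is Dickman's function, and $\varrho(u)=e^{-(1+o(1))u\log u}$ as $u\to\infty$; see \cite{HT}. So the exponent $cu$ is right up to a factor of order $\log u$. In particular, {\sl the maximal number of edges is $o(n^2)$ if and only if $\log(r+2)=o(\log n)$.}

For representability we get at once the following.

\begin{cor}\label{c1}
If a graph of order $n$ with at least $\delta n^2$ edges, $\delta>0$, is representable with $S$, then
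$$
|S|+2\ge n^{c/\log(1/\delta)} .
$$
\end{cor}

Thus dense graphs need a power of $n$ primes, where unit equations give only a multiple of $\log n$. The next statement covers $a+b$, $a-b$ and $ab+1$.

\begin{cor}\label{c2}
Let $K,\Gamma,r$ be as in Theorem \ref{main}, and let $f(x,y)=a_1xy+a_2x+a_3y+a_4\in K[x,y]$ with $a_1a_4\ne a_2a_3$. If $A,B\subset K$ have at most $n$ elements each, then $f(a,b)\in\Gamma$ for at most $16\,n^{2-c/\log(r+2)}$ pairs $(a,b)\in A\times B$.
\end{cor}

This yields a density version of the theorem of Erd\H{o}s and Tur\'an. Nothing is assumed about the size of the integers.

\begin{cor}\label{c3}
Let $A$ and $B$ be sets of $n$ positive integers, and let $E\subseteq A\times B$ with $|E|\ge\delta n^2$, $\delta>0$. Then each of the products
$$
\prod_{(a,b)\in E}(a+b),\qquad \prod_{(a,b)\in E}(ab+1)
$$
has at least $n^{c/\log(16/\delta)}-2$ distinct prime factors.
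\end{cor}

There is also a consequence of sum-product type.

\begin{cor}\label{c4}
If $A\subset K^*$ is finite and non-empty and $|A+A|\le t|A|$, then $A$ contains at least $|A|^{c/(2\log 4t)}-2$ multiplicatively independent elements.
\end{cor}

We have not closed the gap between Theorem \ref{main} and the example above.

\vskip2mm
\noindent{\bf Question 1.} For $r\ge\log n$, can $e^{-cu}$ be replaced by $u^{-cu}$?

\section{Packings with many contacts}
\label{s3}

By a {\sl packing} we mean a finite set of points of a Euclidean space with mutual distances at least $1$. Two points at distance exactly $1$ form a {\sl contact} and are called {\sl neighbours}. A packing of $m$ points has circumradius at least $\sqrt{1/2-1/(2m)}$, with equality for the regular simplex. The following theorem says that many contacts force a large part of the packing to be almost extremal for this inequality. The dimension is arbitrary.

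\begin{theorem}\label{pack}
There is an absolute constant $C_0\ge2$ with the following property. Let $0<\delta\le1/2$ and $0<\theta\le1/C_0$. Let $X,Y$ be disjoint subsets of a packing, with at least $\delta|X||Y|$ contacts between them. Suppose that
$$
\min(|X|,|Y|)\ge\theta^{-C_0\log(1/\delta)},\qquad \log(|X|+|Y|)\le1/\theta .
$$
Then there are $X'\subseteq X$ and $Y'\subseteq Y$, with at least $\delta^{C_0}|X||Y|$ contacts between them, such that $X'\cup Y'$ lies in a ball of radius $\sqrt{1/2+C_0\theta}$.
\end{theorem}

Seen from the centre of this ball, most pairs of points are nearly orthogonal. To make this precise, fix $0<\theta\le1/2$ and an integer $k\ge1$. For $\sigma>0$, call a finite family of vectors $(\eta_x)$ with a probability measure $\mu$ on its index set {\sl $\sigma$-admissible} if
$$
\mu(x)\le\theta^{2k+1},\qquad |\eta_x|^2\le\sigma/\theta,\qquad \ip{\eta_x}{\eta_y}\le\sigma\quad(x\ne y).
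$$
If a packing lies in a ball with centre $o$ and radius $\sqrt{1/2+\sigma}$, where $\sigma\ge\theta$, then the vectors $x-o$ satisfy the last two conditions.

\begin{lemma}\label{mom}
Let $\eta$ and $\eta'$ be independent random members of a $\sigma$-admissible and a $\sigma'$-admissible family. Then for every linear map $J$ of norm at most $1$,
$$
\E\,\ip{\eta}{J\eta'}^{2k}\le4(\sigma\sigma')^k .
$$
\end{lemma}

As a by-product we obtain a geometric analogue of Theorem \ref{main}.

\begin{cor}\label{c5}
Among $n$ points of $\R^d$ the minimal distance occurs at most $n^{2-c'/\log(d+2)}$ times, where $c'>0$ is absolute.
\end{cor}

\section{The order of magnitude for fixed $S$}
\label{s4}

Let $K$ be a number field of degree $d$, and $S$ a finite, possibly empty set of its prime ideals. Let $O_S$ be the ring of $S$-integers and $r$ the rank of $O_S^*$. For $K=\Q$ we have $r=|S|$.

\begin{theorem}\label{sparse}
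{\rm i)} Let $A\subset O_S$ have $n\ge2$ elements, and put $\ell=\lfloor\log_2n\rfloor$. Then
$$
e\big(\G(A,O_S^*)\big)\le Cn\binom{r+\ell-1}{r}\le Cn(\log_2n)^r ,
$$
where $C=2$ if $K=\Q$, and $C=10^{7d}$ in general.

\vskip1mm
\noindent{\rm ii)} For all large $n$ there is a set $A\subset O_S$ of $n$ elements such that $e\big(\G(A,O_S^*)\big)\gg_{K,S}n(\log n)^r$.
\end{theorem}

The proof is elementary. It uses that $O_S^*$ is the full unit group of a ring.

\vskip2mm
\noindent{\bf Question 2.} Is $e(\G(A,\Gamma))\ll_\Gamma n(\log n)^r$ for every finitely generated $\Gamma\subset\C^*$ of rank $r$ and every $A$ with $|A|=n\geq 2$?

\section{Proofs of the results stated in Section \ref{s2}}
\label{p2}

We use Theorem \ref{pack} and Lemma \ref{mom}; their proofs do not depend on this section. Put $L=r+2$.

It suffices to prove Theorem \ref{main} for number fields. Indeed, after a M\"obius transformation all vertices lie in $K$. By the Nullstellensatz, the $\Q$-algebra generated by the vertices and the inverses of their differences has a homomorphism into a number field. This map keeps the vertices distinct. The images of the cross-ratios of the $4$-cycles generate a group of rank at most $r$. So we assume that $K$ is a number field, that $\Gamma$ is finitely generated, and that $G$ is a $\Gamma$-graph.

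For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $w_v=[K_v:\Q_v]/[K:\Q]$. Let $\epsilon_v=1$ if $v$ is infinite and $\epsilon_v=0$ otherwise, so that $\sum_vw_v\epsilon_v=1$. Let $h$ be the absolute logarithmic height on $\PP^1(K)$. For $\gamma\in K^*$,
$$
\sum_vw_v\log|\gamma|_v=0,\qquad \sum_vw_v\big|\log|\gamma|_v\big|=2h(\gamma).
$$
For distinct points $x=(a_1:a_2)$ and $y=(b_1:b_2)$ put
$$
\lambda_v(x,y)=\log\frac{2^{\epsilon_v}\max(|a_1|_v,|a_2|_v)\max(|b_1|_v,|b_2|_v)}{|a_1b_2-a_2b_1|_v}\ \ge0 .
$$
Whenever the terms are defined, we have
\begin{gather}
\sum_vw_v\lambda_v(x,y)=h(x)+h(y)+\log2,\label{l1}\\
\min\big(\lambda_v(x,y),\lambda_v(y,z)\big)\le\lambda_v(x,z)+\epsilon_v\log4,\label{l2}\\
\log|(x,x';y,y')|_v=\lambda_v(x,y')+\lambda_v(x',y)-\lambda_v(x,y)-\lambda_v(x',y').\label{l3}
\end{gather}
Here \eqref{l2} is the triangle inequality for the chordal metric. That metric equals $e^{-\lambda_v}$ at finite places, and lies between $e^{-\lambda_v}$ and $2e^{-\lambda_v}$ at infinite places.

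We need two known results on linear equations.

\vskip2mm
\noindent{\bf Theorem A.} (Beukers and Schlickewei \cite{BS}) {\sl The equation $p+q=1$ has at most $2^{8t+8}$ solutions $(p,q)$ in a finitely generated subgroup of $(\C^*)^2$ of rank $t$.}

\vskip2mm
\noindent{\bf Theorem B.} (Beukers and Zagier \cite{BZ}; see also \cite[Section 2]{BS}) {\sl There is an absolute constant $c_0>0$ such that the following holds. If $\alpha,\beta$ are non-zero algebraic numbers and $(1,1)$, $(p_1,q_1)$, $(p_2,q_2)$ are distinct solutions of $\alpha p+\beta q=1$ in non-zero algebraic numbers, then $h(p_1)+h(q_1)+h(p_2)+h(q_2)\ge c_0$.}

\vskip2mm
They will be applied to the following identity. For distinct points $x_1,x_2,x_3,y_3$ there are $\alpha,\beta\in K^*$ such that
\begin{equation}\label{lin}
\alpha\,(x_1,x_3;y,y_3)+\beta\,(x_2,x_3;y,y_3)=1\qquad(y\ne x_1,x_2,x_3).
\end{equation}
To see this, move $x_3$ to $\infty$; the cross-ratios become $(x_i-y)/(x_i-y_3)$. Distinct $y$ give distinct solutions, and $y=y_3$ gives $(1,1)$.

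\begin{lemma}\label{rank}
Let $\gamma_1,\dots,\gamma_t\in\Gamma$ and $\ell_v=(\log|\gamma_i|_v)_{i\le t}\in\R^t$.

\noindent{\rm i)} We have $\sum_vw_v\max_i\big|\log|\gamma_i|_v\big|\le2r\max_ih(\gamma_i)$.

\noindent{\rm ii)} For every norm on $\R^t$ we have $\sum_vw_v\|\ell_v\|\le r\max\|\sum_ve_vw_v\ell_v\|$, where the maximum is over all choices of signs $e_v=\pm1$.
\end{lemma}

\begin{proof}
The matrix $(\log|\gamma_i|_v)_{i,v}$ has finitely many non-zero entries and has rank at most $r$.

i) Among its rows choose a basis of the row space spanning the largest volume. By Cramer's rule every row is a combination of these with coefficients in $[-1,1]$. This gives the bound.

ii) In the span of the $\ell_v$ choose a basis of unit vectors spanning the largest volume. By Cramer's rule its coordinate functionals $\phi_j$ have norm at most $1$. We have $\|\ell_v\|\le\sum_j|\phi_j(\ell_v)|$. For each $j$ and suitable signs, $\sum_vw_v|\phi_j(\ell_v)|=\phi_j(\sum_ve_vw_v\ell_v)$. Now sum over $j$.
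\end{proof}

\begin{lemma}\label{height}
Let $x\ne x_0$ be vertices of $G$ with $r+2$ common neighbours $y_0,\dots,y_{r+1}$. If $x_0$ and all $y_i$ have height at most $T$, where $T\ge1$, then $h(x)\ll LT$.
\end{lemma}

\begin{proof}
The $r+1$ numbers $(x,x_0;y_i,y_0)$, $i\ge1$, are multiplicatively dependent. By \eqref{l3} there are integers $m_0,\dots,m_{r+1}$, not all zero, such that $\sum_im_i\lambda_v(x,y_i)=\sum_im_i\lambda_v(x_0,y_i)$ for all $v$. Choose $j$ with $|m_j|$ maximal. Then
$$
\lambda_v(x,y_j)\le\sum_{i\ne j}\lambda_v(x,y_i)+\sum_i\lambda_v(x_0,y_i).
$$
All terms are non-negative. Hence the inequality stays true if each $\lambda_v(x,y_i)$ is replaced by its minimum with $\lambda_v(x,y_j)$. By \eqref{l2} this minimum is at most $\lambda_v(y_i,y_j)+\epsilon_v\log4$. Multiply by $w_v$, sum over $v$ and use \eqref{l1}.
\end{proof}

The next lemma turns edges into contacts. Replacing points by small circles in order to use the positivity of energy is a standard device, see Favre and Rivera-Letelier \cite{FRL}. Positivity of $p$-adic and real kernels is also the basis of the work on the Erd\H{o}s--Tur\'an problem reported in \cite{AB}. We choose the radii so that nothing is lost along the edges.

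\begin{lemma}\label{embed}
Let $X,Y$ be disjoint sets of vertices of $G$, not containing $\infty$, such that each vertex of either set has a neighbour in the other. Let $x_0,y_0$ be vertices outside $X\cup Y$, with $x_0$ adjacent to all of $Y$ and $y_0$ adjacent to all of $X$. Suppose that all these vertices have height at most $H$, where $H\ge1$. Then there are a number $R$ with $0<R\ll LH$ and points $\xi_x$ $(x\in X\cup Y)$ of a Euclidean space with the following properties.

\noindent{\rm i)} For $x\ne y$ we have $|\xi_x-\xi_y|\ge1$, with equality if $x\in X$ and $y\in Y$ are adjacent.

\noindent{\rm ii)} For every choice of signs $e_v$ there is a linear map $J$ of norm at most $1$ such that
$$
\sum_ve_vw_v\log|(x,x';y,y')|_v=R\,\ip{\xi_x-\xi_{x'}}{J(\xi_y-\xi_{y'})}
$$
whenever $x,x'\in X$ are both adjacent to $y,y'\in Y$.
\end{lemma}

\begin{proof}
Write $x\sim y$ if $\{x,y\}$ is an edge between $X$ and $Y$, and put $\rho_v(x)=2^{-\epsilon_v}\min_{y\sim x}|x-y|_v$. We define symmetric kernels $g_v$ on $X\cup Y$ such that

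\vskip1mm
(a) $g_v(x,x)=-\log\rho_v(x)$;

(b) $g_v(x,y)\le-\log|x-y|_v$ for $x\ne y$, with equality if $x\sim y$;

(c) $\sum_{x,y}a_xa_yg_v(x,y)\ge0$ for all real $a_x$ with $\sum a_x=0$.
\vskip1mm

For finite $v$ let $g_v(x,y)=-\log\max(|x-y|_v,\rho_v(x),\rho_v(y))$. Then (a) and (b) are clear, and $g_v=0$ for almost all $v$. For each real $t$ the relation $g_v(x,y)\ge t$ is symmetric and transitive, so its indicator matrix is positive semidefinite. Integration over $t\geq\min g_v$ gives (c).

For infinite $v$, embed $K$ in $\C$ by $v$. Let $g_v(x,y)$ be the mean of $-\log|z-z'|$, where $z$ and $z'$ run independently over the circles $|z-x|=\rho_v(x)$ and $|z'-y|=\rho_v(y)$. The mean of $\log|z-z'|$ over $z'$ is $\log\max(|z-y|,\rho_v(y))$. This formula, applied twice, gives (a) and (b); note that for $x\sim y$ the two open discs are disjoint. Property (c) is the non-negativity of the logarithmic energy of a signed measure of total mass $0$, see \cite[Lemma I.1.8]{ST}.

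By (c) there are vectors $\zeta_{x,v}$ in a Euclidean space $E_v$, with $E_v=0$ for almost all $v$, such that for all $x,x',y,y'$
$$
\ip{\zeta_{x,v}-\zeta_{x',v}}{\zeta_{y,v}-\zeta_{y',v}}
=w_v\big(g_v(x,y)+g_v(x',y')-g_v(x,y')-g_v(x',y)\big).
$$
Put $\zeta_x=(\zeta_{x,v})_v\in\bigoplus_vE_v$ and $D(x)=\sum_vw_vg_v(x,x)$. By (b) and the product formula,
\begin{equation}\label{dist}
|\zeta_x-\zeta_y|^2\ge D(x)+D(y)\quad(x\ne y),\quad\text{with equality if }x\sim y.
\end{equation}

We claim that $D(x)\ll LH$. By symmetry let $x\in X$. Fix $y'\sim x$, and for $y\sim x$ put $\gamma_y=(x,x_0;y,y')\in\Gamma$. By \eqref{l1} and \eqref{l3}, $h(\gamma_y)\ll H$. Also by \eqref{l3}, $\lambda_v(x,y)-\lambda_v(x_0,y)\le\lambda_v(x,y')+\big|\log|\gamma_y|_v\big|$. Together with \eqref{l2} this gives
$$
\lambda_v(x,y)\le\lambda_v(x,x_0)+\epsilon_v\log4+\lambda_v(x,y')+\big|\log|\gamma_y|_v\big| .
$$
Since $g_v(x,x)\le\max_{y\sim x}\lambda_v(x,y)$, the claim follows from \eqref{l1} and Lemma \ref{rank} i).

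Choose $0<R\ll LH$ with $D(x)\le R/2$ for all $x$. Take orthonormal vectors $b_x$ orthogonal to all $E_v$, and set
$$
\xi_x=R^{-1/2}\big(\zeta_x+\sqrt{R/2-D(x)}\;b_x\big).
$$
Then i) follows from \eqref{dist}. For ii), let $J$ be multiplication by $-e_v$ on $E_v$, put $Jb_x=0$, and use the case of equality in (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\delta=n^{-c/\log L}$ and suppose that $e(G)>\delta n^2$. Then $\delta<1/2$ and
$$
n^c=L^{\log(1/\delta)}\ge\max(L,1/\delta)^{\log2}.
$$
Hence, given any absolute constant $C$, we may assume by taking $c$ small that
\begin{equation}\label{room}
(L/\delta)^{C}L^{C\log(1/\delta)}\le n^{1/10}.
\end{equation}
All other constants below are chosen independently of $c$, and $c$ is chosen last.

By \eqref{lin} and Theorem A with $t\le2r+1$, three vertices have at most $2^{16L}$ common neighbours. By convexity, the number of pairs consisting of a vertex and three of its neighbours is at least $n(\delta n)^3/6$. So $\delta^3n\le2^{16L}$, and therefore
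\begin{equation}\label{logn}
\log n\ll L .
\end{equation}

\vskip1mm
\noindent{\sl Step 1. A star of almost minimal height.} By deleting vertices we pass to a non-empty subgraph, again called $G$, in which all degrees are at least $\delta n$. Put $m=\lceil\sqrt n\,\rceil$. A {\sl star} is a vertex together with $m$ of its neighbours. Let $T_0$ be the infimum of $\max_{x\in\Sigma}h(\phi(x))$ over all stars $\Sigma$ of $G$ and all M\"obius transformations $\phi$ over $K$. Put $T=T_0+1$. After a M\"obius transformation there is a star, with centre $x_0$ and set of leaves $Y_0$, whose vertices have height at most $T$.

Let $d(x)$ be the number of neighbours of $x$ in $Y_0$. Then $\sum d(x)\ge\delta mn$, so $\sum d(x)^2\ge\delta^2m^2n$. Hence there is $y_0\in Y_0$ such that the sum of $d(x)$ over the neighbours $x$ of $y_0$ is at least $\delta^2mn$. Let $X$ be the set of those neighbours of $y_0$ which are outside the star, are different from $\infty$, and have at least $r+2$ neighbours in $Y_0\setminus\{y_0,\infty\}$. Let $Y$ be the set of vertices of $Y_0\setminus\{y_0,\infty\}$ having a neighbour in $X$. These restrictions lose $O(Ln)$ edges. By \eqref{room}, at least $\delta^3mn$ edges remain between $X$ and $Y$. In particular $|X|\ge\delta^3n$ and $|Y|\ge\delta^3m$.

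By Lemma \ref{height} the vertices of $X$ have height $O(LT)$. So Lemma \ref{embed} provides a packing $(\xi_x)$ with
$$
R\ll L^2T .
$$

\vskip1mm
\noindent{\sl Step 2. Cross-ratios of small height.} Put $\theta=c_2L^{-3}$, where $c_2>0$ is a small absolute constant. By \eqref{room} and \eqref{logn}, Theorem \ref{pack} applies with $\delta^3$ in place of $\delta$. As noted at the start of its proof, we may count only those contacts which come from edges of $G$. We obtain $X'\subseteq X$ and $Y'\subseteq Y$ whose images lie in a ball with centre $o$ and radius $\sqrt{1/2+C_0\theta}$, and which are joined by at least $\delta_1mn$ edges, where $\delta_1=\delta^{3C_0+3}$. Thus $|X'|\ge\delta_1n$, $|Y'|\ge\delta_1m$, and the edge density between $X'$ and $Y'$ is at least $\delta_1$.

Let $k$ be the least integer with $4^{-k}\le\delta_1^9/10$. Then $k\ll\log(1/\delta)$. By \eqref{room} the vectors $\xi_x-o$, with the uniform measure on $X'$ or on $Y'$, form $C_0\theta$-admissible families.

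For $q=(x,x',y,y')\in X'^2\times Y'^2$ put $\gamma(q)=(x,x';y,y')$ if $x,x'$ are both adjacent to $y,y'$, and $\gamma(q)=1$ otherwise. Let $\ell_v(q)=\log|\gamma(q)|_v$, and let $\|\cdot\|$ be the $L^{2k}$-norm for the uniform probability measure on the quadruples. Expand the inner product in Lemma \ref{embed} ii) into four terms of the form $\pm\ip{\xi_x-o}{J(\xi_y-o)}$. By Lemma \ref{mom} each has norm at most $2C_0\theta$. Hence $\|\sum_ve_vw_v\ell_v\|\le8C_0R\theta$ for all signs $e_v$. Lemma \ref{rank} ii) now gives
$$
\|h(\gamma(\cdot))\|\le\frac12\sum_vw_v\|\ell_v\|\le4C_0rR\theta\ll c_2T .
$$
Put $c_1=\min(1/2,c_0/10)$, and fix $c_2$ so that this norm is at most $c_1T/2$. By Markov's inequality,
\begin{equation}\label{few}
h(\gamma(q))>c_1T\ \text{ for a proportion at most }\delta_1^9/10\text{ of the quadruples }q.
\end{equation}

\vskip1mm
\noindent{\sl Step 3. Descent.} By convexity, all four edges are present for a proportion at least $\delta_1^4$ of the quadruples. Discard the quadruples in \eqref{few} and those with $y=y'$; a proportion at least $\delta_1^4/2$ is left. So we can fix $x$ and $y\ne y'$ such that at least $\delta_1^4|X'|/2\ge m$ neighbours $x'$ of $y$ satisfy $h((x,x';y,y'))\le c_1T$. The M\"obius transformation $z\mapsto(x,z;y,y')$ sends $y$ to $\infty$, which has height $0$. Therefore $T_0\le c_1T\le(T_0+1)/2$, that is, $T\le2$.

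Again by convexity, all nine edges are present for a proportion at least $\delta_1^9$ of the tuples $(x_1,x_2,x_3,y_1,y_2,y_3)\in X'^3\times Y'^3$. By \eqref{room} and \eqref{few}, one of these tuples consists of distinct vertices and satisfies
$$
h\big((x_i,x_3;y_j,y_3)\big)\le c_1T\le c_0/5\qquad(i,j\in\{1,2\}).
$$
In view of \eqref{lin} this contradicts Theorem B.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Apply Theorem \ref{main} to $\Z_S^*$, which has rank $|S|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
The number $f(a,b)$ is the determinant of the vectors $(a,1)$ and $(-a_3b-a_4,a_1b+a_2)$. These vectors define injections of $A$ and of $B$ into $\PP^1(K)$. If $f(a,b)\in\Gamma$, then $a$ and $b$ have different images. Colour the image points red or blue at random. For some colouring, at least a quarter of the pairs with $f(a,b)\in\Gamma$ have $a$ red and $b$ blue. These pairs are the edges of a bipartite graph of order at most $2n$. It is a $\Gamma$-graph, since the cross-ratios of its $4$-cycles are $f(a,b)f(a',b')/(f(a,b')f(a',b))$. Now apply Theorem \ref{main}.
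\end{proof}

\begin{proof}[Proof of Corollaries \ref{c3} and \ref{c4}]
For Corollary \ref{c3}, apply Corollary \ref{c2} to the group generated by the prime factors of the product. For Corollary \ref{c4}, apply it to $f(x,y)=x-y$, the sets $A+A$ and $A$, and the group generated by $A$. With $n=|A+A|$ there are at least $|A|^2\ge n^2/t^2$ pairs.
\end{proof}

\section{Proofs of the results stated in Section \ref{s3}}
\label{p3}

\begin{proof}[Proof of Lemma \ref{mom}]
Let $Z$ be the inner product of two independent copies of $\eta$. We use the classical fact that $\E Z^j=|\E\,\eta^{\otimes j}|^2\ge0$ for all $j$. The two indices coincide with probability at most $\theta^{2k+1}$. Hence
$$
\E|Z|^{2k+1}\le2\,\E\max(Z,0)^{2k+1}\le2\big(\sigma^{2k+1}+\theta^{2k+1}(\sigma/\theta)^{2k+1}\big)=4\sigma^{2k+1}.
$$
By H\"older's inequality $|\E\,\eta^{\otimes2k}|\le2\sigma^k$, and similarly for $\eta'$. The expectation in the lemma is the inner product of $\E\,\eta^{\otimes2k}$ and $J^{\otimes2k}\E\,\eta'^{\otimes2k}$, so the Cauchy--Schwarz inequality completes the proof.
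\end{proof}

The heart of the proof of Theorem \ref{pack} is a matrix inequality. Let $\nu$ be a probability measure on a finite set $V$, with all $\nu(x)>0$. Let $\rho$ be a real positive semidefinite matrix indexed by $V$, with $\rho_{xx}=\nu(x)$. Define an operator on $L^2(\nu)$ by
$$
(W_\rho f)(x)=\frac1{\nu(x)}\sum_y\big((\sqrt\rho\,)_{xy}\big)^2f(y).
$$
It is self-adjoint, and its matrix is stochastic. The matrix $\rho'$ with entries $\rho'_{xy}=\rho_{xy}^2/\sqrt{\nu(x)\nu(y)}$ is again positive semidefinite with diagonal $\nu$.

The operator $W_\rho$ describes the square-root measurement of quantum information theory, which Alrabiah and Guruswami \cite{AG} used to bound the size of codes. Its quadratic form is tied to the skew information of Wigner and Yanase \cite{WY}. The following inequality was suggested by Stam's inequality \cite{St} for Fisher information. Writing a geometric mean as an integral of variational expressions, as we do in the proof, goes back to Pusz and Woronowicz \cite{PW}.

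\begin{lemma}\label{stam}
Put $W=W_\rho$ and $W'=W_{\rho'}$. Then for every real $f\in L^2(\nu)$,
$$
\ip{f}{(W-W^2)f}\le6\,\ip{f}{(W'-W)f}.
$$
\end{lemma}

\begin{proof}
Let $\lambda_i$ be the positive eigenvalues of $\rho$, and $u_i$ corresponding orthonormal eigenvectors in $\R^V$. Put $f_{ij}=\sum_xf(x)u_i(x)u_j(x)$. Then $\ip f{Wf}=\sum_{i,j}\sqrt{\lambda_i\lambda_j}\,f_{ij}^2$. For $0<s<1$ define a self-adjoint operator $\Phi_s$ on $L^2(\nu)$ by
$$
q(s):=\ip f{\Phi_sf}=\sum_{i,j}\frac{\lambda_i\lambda_j\,f_{ij}^2}{s\lambda_i+(1-s)\lambda_j}.
$$
Let $\omega$ be the probability measure $ds/(\pi\sqrt{s(1-s)})$ on $(0,1)$. For $a,b>0$ we have $\int(sa+(1-s)b)^{-1}d\omega=(ab)^{-1/2}$. Hence $W=\int\Phi_s\,d\omega$. In the same way $W'=\int\Phi'_s\,d\omega$, where $\Phi_s'$ is formed from $\rho'$.

Let $\psi_x$ be unit vectors with $\rho_{xy}=\sqrt{\nu(x)\nu(y)}\ip{\psi_x}{\psi_y}$. We claim that
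\begin{equation}\label{var}
q(s)=\max_O\ \E\Big(2f(x)\ip{\psi_x}{O\psi_x}-(1-s)|O\psi_x|^2-s|O^{\mathsf T}\psi_x|^2\Big),
\end{equation}
where $x$ has law $\nu$ and $O$ runs over all linear maps. Compressing $O$ to the span of the $\psi_x$ does not decrease the expression. So the right side depends only on $\rho$, and we may take $\psi_x=(\sqrt{\lambda_i/\nu(x)}\,u_i(x))_i$. The expectation then becomes
$$
\sum_{i,j}\Big(2\sqrt{\lambda_i\lambda_j}\,f_{ij}O_{ij}-\big(s\lambda_i+(1-s)\lambda_j\big)O_{ij}^2\Big).
$$
This proves \eqref{var}, with the maximum at $O_{ij}=\sqrt{\lambda_i\lambda_j}\,f_{ij}/(s\lambda_i+(1-s)\lambda_j)$.

For this $O$ put
$$
g(x)=\ip{\psi_x}{O\psi_x},\quad \alpha=\E|O\psi_x|^2=\sum_{i,j}\lambda_jO_{ij}^2,\quad \beta=\E|O^{\mathsf T}\psi_x|^2=\sum_{i,j}\lambda_iO_{ij}^2 .
$$
The explicit formulas give
$$
g=\Phi_sf,\qquad q(s)=(1-s)\alpha+s\beta,\qquad \frac{dq}{ds}=\alpha-\beta .
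$$
Moreover $\alpha,\beta\ge\|g\|^2$. Hence $j(s):=q(s)-\|\Phi_sf\|^2\ge0$. As $f$ is arbitrary, this shows that $0\le\Phi_s\le I$. We also get
\begin{equation}\label{der}
-s\frac{dq}{ds}=q(s)-\alpha\le j(s).
\end{equation}
Put $\Delta=\int j\,d\omega$.

The matrix $\rho'$ corresponds to the vectors $\psi_x\otimes\psi_x$. Insert $\widetilde O=(O\otimes I+I\otimes O)/2$ into \eqref{var} for $\rho'$. We have $\ip{\psi_x\otimes\psi_x}{\widetilde O(\psi_x\otimes\psi_x)}=g(x)$ and $|\widetilde O(\psi_x\otimes\psi_x)|^2=(|O\psi_x|^2+g(x)^2)/2$, and similarly for the transpose. Therefore
$$
\ip f{\Phi'_sf}\ge2q(s)-\tfrac12q(s)-\tfrac12\|g\|^2=q(s)+\tfrac12j(s).
$$
Integration gives
\begin{equation}\label{gain}
\ip f{(W'-W)f}\ge\Delta/2 .
\end{equation}

The function $q$ is convex and $q(s)=q(1-s)$. So $q(s)\ge q(1/2)$ for every $f$, and $0\le\Phi_s-\Phi_{1/2}\le I$. Since $Wf$ is the $\omega$-mean of $\Phi_sf$, we obtain
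\begin{align*}
\ip f{(W-W^2)f}&=\Delta+\int\|\Phi_sf-Wf\|^2d\omega
\le\Delta+\int\|(\Phi_s-\Phi_{1/2})f\|^2d\omega\\
&\le\Delta+\int\big(q(s)-q(1/2)\big)\,d\omega .
\end{align*}
We have $\omega((0,t))\le2t/(\pi\sqrt{t(1-t)})$ and $j(t)=j(1-t)$. So by \eqref{der} the last integral is at most
$$
2\int_0^{1/2}\frac{j(t)}t\,\omega((0,t))\,dt\le4\int_0^{1/2}j\,d\omega=2\Delta .
$$
Thus $\ip f{(W-W^2)f}\le3\Delta$, and the lemma follows from \eqref{gain}.
\end{proof}

For points $x,y$ of a packing put $N(x,y)=|x-y|^2-1$. Then $N(x,x)=-1$, $N(x,y)\ge0$ for $x\ne y$, and $N$ vanishes on contacts. For a probability measure $\tau$ on the packing write
$$
N(\tau)=\sum_{x,y}\tau(x)\tau(y)N(x,y),\qquad \|\tau\|^2=\sum_x\tau(x)^2 .
$$
The next lemma converts a distribution on pairs for which $N$ is small into a {\sl product} distribution for which $N$ is small.

\begin{lemma}\label{product}
Let $P$ be a real symmetric matrix of rank at most $D$, indexed by a packing $V$. Suppose that $\sum_{x,y}P_{xy}^2=1$ and that $\sum_yP_{xy}^2\le\kappa$ for all $x$. Then for every $\Lambda>0$ there is a probability measure $\tau$ on $V$ with
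$$
N(\tau)+\Lambda\|\tau\|^2\le7\sum_{x,y}P_{xy}^2N(x,y)+6\kappa D^2+\Lambda\kappa D .
$$
\end{lemma}

\begin{proof}
Remove the zero rows and columns of $P$. Let $\rho$ be the matrix square of $P$, put $\nu(x)=\rho_{xx}\le\kappa$, and let $W,W'$ be as in Lemma \ref{stam}. For a stochastic matrix $M$ which is self-adjoint on $L^2(\nu)$ put
$$
N[M]=\sum_{x,y}\nu(x)M_{xy}N(x,y)=2\sum_f\ip f{(I-M)f}-1,
$$
where $f$ runs over the coordinate functions of the Euclidean space.

The matrix $(P_{xy}^2/\nu(x))$ is of this kind. Its quadratic form is $\sum p_ip_jf_{ij}^2$, where the $p_i$ are the eigenvalues of $P$ and $f_{ij}$ is formed with the eigenvectors of $P$. The quadratic form of $W$ is $\sum|p_ip_j|f_{ij}^2$. Hence $N[W]\le\sum P_{xy}^2N(x,y)$.

Let $\Pi$ be the orthogonal projection onto the range of $\rho$. From $\sqrt\rho=\Pi\sqrt\rho$ and the Cauchy--Schwarz inequality we get
\begin{equation}\label{proj}
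\big((\sqrt\rho\,)_{xy}\big)^2\le\Pi_{xx}\,\nu(y),\qquad\text{where }\sum_x\Pi_{xx}\le D.
\end{equation}
The same holds for $\rho'$ with $D^2$ in place of $D$. Only the diagonal terms of $N[W']$ can be negative, so $N[W']\ge-\kappa D^2$. By Lemma \ref{stam},
$$
N[W^2]\le N[W]+6\big(N[W]-N[W']\big)\le7N[W]+6\kappa D^2 .
$$
Finally, consider the probability measures $\tau_y(x)=((\sqrt\rho\,)_{xy})^2/\nu(y)$. We have $\sum_y\nu(y)N(\tau_y)=N[W^2]$. By \eqref{proj}, $\sum_y\nu(y)\|\tau_y\|^2\le\sum_x\Pi_{xx}\nu(x)\le\kappa D$. So one of the $\tau_y$ has the required property.
\end{proof}

A matrix of low rank will be obtained from the following well-known result.

\vskip2mm
\noindent{\bf Theorem C.} (Johnson and Lindenstrauss \cite{JL}) {\sl Let $0<\varepsilon<1$. Any $n\ge2$ points of a Euclidean space can be mapped into a Euclidean space of dimension $O(\varepsilon^{-2}\log n)$ so that each squared distance changes by a factor between $1-\varepsilon$ and $1+\varepsilon$.}

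\begin{proof}[Proof of Theorem \ref{pack}]
We prove slightly more. Fix any set of at least $\delta|X||Y|$ contacts between $X$ and $Y$. Only these are counted as contacts below, so the conclusion holds for them too.

Repeatedly delete points of $X$ with fewer than $\delta|Y|/3$ neighbours and points of $Y$ with fewer than $\delta|X|/3$ neighbours, where $|X|,|Y|$ are the original sizes. Not all contacts disappear. We replace $X,Y$ by the surviving sets and $\delta$ by $\delta/3$, which affects only the value of $C_0$. Now each point of either set has at least a proportion $\delta$ of the other set as neighbours.

Put $k=\lceil C_1\log(1/\delta)\rceil$, where $C_1$ is a large absolute constant; in particular $2^{-k}\le\delta/100$. Taking $C_0$ large in terms of $C_1$, we may assume that $\theta$ is small and that $|X|,|Y|\ge\theta^{-21k}$. Put $M=\lceil\theta^{-2k-1}\rceil$.

Given a centre $o$, write $\varphi(x)=|x-o|^2-1/2$. Then
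\begin{equation}\label{phi}
2\ip{x-o}{y-o}=\varphi(x)+\varphi(y)-N(x,y).
\end{equation}
For each probability measure $\tau$ on the packing it follows that
\begin{equation}\label{Ntau}
-\|\tau\|^2\le N(\tau)\le2\,\E_\tau\varphi,
\end{equation}
with equality on the right if $o$ is the barycentre of $\tau$. Applying this to the uniform measure on the points with $\varphi<-\theta$, we see that there are fewer than $1/\theta$ such points.

\vskip2mm
\noindent{\sl Step 1. Passing to neighbours.} Let $U$ be a subset of $X$ or of $Y$ with $|U|\ge M$, and let $Z$ be the other one of the sets $X,Y$. Suppose that $\varphi\le\sigma$ on $U$, where $\sigma\ge\theta$. We claim that at least $\delta|Z|/4$ points $z\in Z$ have at least $\delta|U|/2$ neighbours in $U$ and satisfy $-\theta\le\varphi(z)\le100\sigma$.

At least $\delta|Z|/2$ points of $Z$ have that many neighbours, and $\delta|Z|/4\ge2M$. So it suffices to show that fewer than $M$ of them have $\varphi(z)>100\sigma$. Suppose that $M$ of them do. By \eqref{phi} the corresponding vectors $\eta_z=(z-o)/\varphi(z)$, with the uniform measure, form a $(100\sigma)^{-1}$-admissible family. The vectors $x-o$, $x\in U$, form a $\sigma$-admissible family. By Lemma \ref{mom},
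$$
\E\,\ip{\eta_z}{x-o}^{2k}\le4\cdot100^{-k}.
$$
On the other hand, each of these $z$ has at least $\delta|U|/4$ neighbours $x\in U$ with $\varphi(x)\ge-\theta$. For them $\ip{\eta_z}{x-o}\ge1/5$ by \eqref{phi}. Hence $\delta\le16\cdot4^{-k}$, which is false. This proves the claim.

\vskip2mm
From now on let $\sigma\ge\theta$ be minimal such that some $M$ points of $X$, or some $M$ points of $Y$, lie in a ball of radius $\sqrt{1/2+\sigma}$. Let $o$ be the centre of this ball. Two applications of Step 1 give $X'\subseteq X$ and $Y'\subseteq Y$ such that
$$
|X'|\ge\delta|X|/4,\qquad |Y'|\ge\delta|Y|/4,\qquad |\varphi|\le10^4\sigma\ \text{ on }V=X'\cup Y',
$$
and such that there are at least $\delta|X'||Y'|/2$ contacts between $X'$ and $Y'$. If $\sigma\le100\theta$, the theorem follows. We assume that $\sigma>100\theta$ and derive a contradiction.

\vskip2mm
\noindent{\sl Step 2. A matrix of low rank.} Let $\mu$ be the average of the uniform measures on $X'$ and $Y'$. Its atoms are at most $\theta^{20k}$. In this step, expectations and norms refer to $\mu\times\mu$. Contacts have probability at least $\delta/4$. By \eqref{phi} and Lemma \ref{mom}, the $L^{2k}$-norm of $N$ is at most $6\cdot10^4\sigma$.

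Squared distances in $V$ are at most $4\sigma/\theta$. Apply Theorem C with $\varepsilon=\theta/400$. We obtain points $\tilde x$ in dimension $t\ll\theta^{-3}$ such that $\widetilde N(x,y)=|\tilde x-\tilde y|^2-1$ satisfies $|\widetilde N-N|\le\sigma/100$. Put
$$
B=2\cdot10^5\sigma,\qquad b=\frac{\sigma}{100B}=\frac1{2\cdot10^7},\qquad Q(x,y)=\Big(1-\frac{\widetilde N(x,y)}B\Big)^{k-1}.
$$
The matrix $Q$ has rank at most $(t+2)^{k-1}\le\theta^{-4k}$, and $|Q(x,y)|\le\theta^{-k}$. The contacts give
$$
\E\,Q^2\ge\frac\delta4(1-b)^{2k-2}\ge\theta^{2k}.
$$

To estimate $\E\,Q^2N$ we distinguish three ranges. If $\widetilde N\le2\sigma/100$, then $N\le3\sigma/100$. If $2\sigma/100<\widetilde N\le B$, then $Q^2N\le2B(1-2b)^{2k-2}$. If $\widetilde N>B$, then $Q^2N\le2B(\widetilde N/B)^{2k}$. The $L^{2k}$-norm of $\widetilde N$ is at most $B/2$. Hence
$$
\E\,Q^2N\le\frac{3\sigma}{100}\,\E\,Q^2+2B(1-2b)^{2k-2}+2B\cdot4^{-k}\le\frac{4\sigma}{100}\,\E\,Q^2,
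$$
provided that $C_1$ is large enough. Therefore the matrix
$$
P_{xy}=Q(x,y)\sqrt{\mu(x)\mu(y)/\E\,Q^2}
$$
satisfies the hypotheses of Lemma \ref{product} with $D=\theta^{-4k}$ and $\kappa=\theta^{16k}$, and $\sum P_{xy}^2N(x,y)\le4\sigma/100$.

\vskip2mm
\noindent{\sl Step 3. A smaller ball.} Apply Lemma \ref{product} with $\Lambda=\sigma\theta^{-11k}\ge2$. We obtain a probability measure $\tau$ on $V$ with
$$
N(\tau)+\Lambda\|\tau\|^2\le0.28\,\sigma+6\theta^{8k}+\sigma\theta^k\le0.3\,\sigma .
$$
By \eqref{Ntau} this implies $\|\tau\|^2\le\theta^{11k}$, so the atoms of $\tau$ are at most $\theta^{5k}$.

Now take the barycentre of $\tau$ as the centre in the definition of $\varphi$. Then $\E_\tau\varphi=N(\tau)/2\le0.15\,\sigma$. We have $\varphi\ge-1/2$ everywhere, and $\varphi\ge-\theta$ with fewer than $1/\theta$ exceptions. Hence
$$
\E_\tau\max(\varphi,0)\le0.15\,\sigma+2\theta<\sigma/4 .
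$$
So the set where $\varphi\le\sigma/2$ has $\tau$-measure at least $1/2$, and it contains at least $\theta^{-5k}/2\ge2M$ points. At least $M$ of them lie in the same one of the sets $X,Y$. Since $\sigma/2\ge\theta$, this contradicts the minimality of $\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c5}]
Let the minimal distance be $1$. Suppose that there are more than $\delta n^2$ contacts, where $\delta=n^{-c'/\log(d+2)}$. For small $c'$ we have \eqref{room} with $L=d+2$. A point has at most $3^d$ neighbours, so $\delta n\le3^d$ and $\log n\ll d$. Split the points into sets $X,Y$ with at least $\delta n^2/2$ contacts between them. Apply Theorem \ref{pack} with $\theta=c_3/d$, where $c_3$ is a small absolute constant. Let $o$ be the centre of the resulting ball, and let $x,x'$ be independent and uniform in $X'$. Lemma \ref{mom} with $k=1$ gives
$$
4(C_0\theta)^2\ge\E\,\ip{x-o}{x'-o}^2\ge\frac{(\E|x-o|^2)^2}d\ge\frac1{16d}.
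$$
This is false for small $c_3$.
\end{proof}

\section{Proofs of the results stated in Section \ref{s4}}
\label{p4}

We remove the places one at a time by repeated halving. A similar recursion is used for incidences of points and boxes, see \cite{BCSTT}. Over $\Q$ the last step is the familiar planarity of the tangency graph of Ford circles.

\begin{lemma}\label{centroid}
Let $D$ be an ultrametric on a set $A$ of $n\ge2$ elements. There are a partition of $A$ into classes of size at most $n/2$ and a positive function $F_1$ on $A$ such that $D(x,y)\le F_1(x)F_1(y)$ for all $x,y$, with equality if $x$ and $y$ are in different classes.
\end{lemma}

\begin{proof}
Let $U$ be a closed ball with more than $n/2$ elements which is minimal under inclusion. Let $t>0$ be its diameter, and fix $z\in U$. As classes take $A\setminus U$ and the open balls of radius $t$ inside $U$. Put $F_1(x)=\max(D(x,z),t)/\sqrt t$. The assertion follows from the ultrametric inequality.
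\end{proof}

\begin{lemma}\label{count}
Let $A\subset\C$ have $n<2^{\ell+1}$ elements, where $\ell\ge1$. Let $D_1,\dots,D_r$ be ultrametrics on $A$, and $F$ a positive function on $A$, such that
$$
\Psi(x,y):=\frac{|x-y|\,D_1(x,y)\cdots D_r(x,y)}{F(x)F(y)}\ge1\qquad(x\ne y).
$$
Let $B\ge1$, and join distinct $x,y$ if $\Psi(x,y)\le B$. Then there are at most $an\binom{r+\ell-1}r$ edges, where $a=26B^4$. If $A\subset\R$ and $B=1$, one can take $a=2$.
\end{lemma}

\begin{proof}
Let first $r=0$. Choose $x$ with $F(x)$ minimal. If $y,y'$ are distinct neighbours of $x$ with $F(y)\le F(y')$, then
$$
F(y)F(y')\le|y-y'|\le2BF(x)F(y'),
$$
so $F(y)\le2BF(x)$. Thus all neighbours of $x$ but at most one lie within distance $2B^2F(x)^2$ of $x$. Their mutual distances are at least $F(x)^2$. By comparing areas, $x$ has at most $(4B^2+1)^2+1\le26B^4$ neighbours. Delete $x$ and repeat.

If $A\subset\R$ and $B=1$, let $x_1<x_2<x_3<x_4$ be points of $A$. Then
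$$
(x_3-x_1)(x_4-x_2)=(x_2-x_1)(x_4-x_3)+(x_4-x_1)(x_3-x_2)\ge2\prod_iF(x_i).
$$
So $\{x_1,x_3\}$ and $\{x_2,x_4\}$ are not both edges. The graph is outerplanar and has at most $2n$ edges.

For $r\ge1$ and $n\geq2$ we use induction on $r+\ell$. Apply Lemma \ref{centroid} to $D_r$. If we omit $D_r$ and replace $F$ by $F/F_1$, the hypothesis still holds, and $\Psi$ is unchanged on pairs from different classes. So at most $an\binom{r+\ell-2}{r-1}$ edges join different classes. If $\ell=1$, the classes have at most one element and we are done. Otherwise each class has fewer than $2^\ell$ elements, and the classes together contain at most $an\binom{r+\ell-2}{r}$ edges. Add the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
i) Let $v_0,\dots,v_r$ be the infinite places together with the places in $S$, where $v_0$ is infinite. Embed $K$ in $\C$ by $v_0$, and put $t_i=w_{v_i}/w_{v_0}$. For distinct $x,y\in A$ the product formula gives
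$$
|x-y|\prod_{i=1}^r|x-y|_{v_i}^{t_i}\ge1,
$$
with equality if $x-y\in O_S^*$. If $v_i$ is finite, then $D_i(x,y)=|x-y|_{v_i}^{t_i}$ is an ultrametric. For $K=\Q$ the result now follows from Lemma \ref{count} with $F=1$ and $B=1$.

If $v_i$ is infinite and $i\ge1$, view $A$ in $\C$ through $v_i$. Choose an integer $j_0$ with $2^{j_0}\ge8\,\mathrm{diam}\,A$. Translate the dyadic squares of side at most $2^{j_0}$ by a common vector, chosen uniformly in $[0,2^{j_0})^2$. For $x\ne y$ let $\Delta_i(x,y)$ be the diameter of the smallest of these squares containing both points, or $2^{j_0}\sqrt2$ if there is none. This is an ultrametric, and $\Delta_i(x,y)\ge|x-y|_{v_i}$. Considering the side length between $4|x-y|_{v_i}$ and $8|x-y|_{v_i}$, we see that $\Delta_i(x,y)\le12|x-y|_{v_i}$ with probability at least $1/2$.

Choose the translations independently. For some choice, a proportion at least $2^{-d}$ of the edges satisfies the last inequality at all these places. Put $D_i=\Delta_i^{t_i}$ and apply Lemma \ref{count} with $F=1$ and $B=12^d$. Since $2^d\cdot26\cdot12^{4d}\le10^{7d}$ and $\binom{r+\ell-1}r\le\ell^r$, part i) follows.

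ii) Fix an integral basis of $K$ and put $m=\lfloor n^{1/d}\rfloor$. Let $A$ be a set of $n$ algebraic integers containing all those with coordinates in $\{1,\dots,m\}$. Take fundamental units of $K$, and for each prime in $S$ a generator of a principal power of it. These are $r$ multiplicatively independent integral $S$-units $\gamma_1,\dots,\gamma_r$. If $0\le k_i\le c_4\log m$, with $c_4=c_4(K,S)>0$ small and $m$ large, then the coordinates of $\gamma_1^{k_1}\cdots\gamma_r^{k_r}$ have absolute value at most $m/2$. So each of these $\gg_{K,S}(\log n)^r$ distinct $S$-units is the difference of at least $(m/2)^d$ pairs from $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} T. Adamczewski and T. F. Bloom, {\it FrontierMath Erd\H{o}s}, arXiv:2609.25050.

\bibitem{AG} O. Alrabiah and V. Guruswami, {\it Binary code rate bounds via classical--quantum channels}, arXiv:2608.09347.

\bibitem{BCSTT} A. Basit, A. Chernikov, S. Starchenko, T. Tao and C.-M. Tran, {\it Zarankiewicz's problem for semilinear hypergraphs}, Forum Math. Sigma {\bf 9} (2021), e59.

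\bibitem{BS} F. Beukers and H. P. Schlickewei, {\it The equation $x+y=1$ in finitely generated groups}, Acta Arith. {\bf 78} (1996), 189--199.

\bibitem{BZ} F. Beukers and D. Zagier, {\it Lower bounds of heights of points on hypersurfaces}, Acta Arith. {\bf 79} (1997), 103--111.

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, {\it The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{ET} P. Erd\H{o}s and P. Tur\'an, {\it On a problem in the elementary theory of numbers}, Amer. Math. Monthly {\bf 41} (1934), 608--611.

\bibitem{FRL} C. Favre and J. Rivera-Letelier, {\it \'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. {\bf 335} (2006), 311--361.

\bibitem{G80} K. Gy\H{o}ry, {\it On certain graphs composed of algebraic integers of a number field and their applications I}, Publ. Math. Debrecen {\bf 27} (1980), 229--242.

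\bibitem{G08} K. Gy\H{o}ry, {\it On certain arithmetic graphs and their applications to diophantine problems}, Funct. Approx. Comment. Math. {\bf 39} (2008), 289--314.

\bibitem{GHT} K. Gy\H{o}ry, L. Hajdu and R. Tijdeman, {\it Representation of finite graphs as difference graphs of $S$-units, I}, J. Combin. Theory Ser. A {\bf 127} (2014), 314--335; arXiv:1408.5873.

\bibitem{GSS} K. Gy\H{o}ry, A. S\'ark\"ozy and C. L. Stewart, {\it On the number of prime factors of integers of the form $ab+1$}, Acta Arith. {\bf 74} (1996), 365--385.

\bibitem{GST} K. Gy\H{o}ry, C. L. Stewart and R. Tijdeman, {\it On prime factors of sums of integers I}, Compositio Math. {\bf 59} (1986), 81--88.

\bibitem{HT} A. Hildebrand and G. Tenenbaum, {\it Integers without large prime factors}, J. Th\'eor. Nombres Bordeaux {\bf 5} (1993), 411--484.

\bibitem{JL} W. B. Johnson and J. Lindenstrauss, {\it Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. {\bf 26} (1984), 189--206.

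\bibitem{PW} W. Pusz and S. L. Woronowicz, {\it Functional calculus for sesquilinear forms and the purification map}, Rep. Math. Phys. {\bf 8} (1975), 159--170.

\bibitem{RZ} O. Roche-Newton and D. Zhelezov, {\it A bound on the multiplicative energy of a sum set and extremal sum-product problems}, arXiv:1410.1156.

\bibitem{Ru} I. Z. Ruzsa, {\it The difference graph of $S$-units}, Publ. Math. Debrecen {\bf 79} (2011), 675--685.

\bibitem{ST} E. B. Saff and V. Totik, {\it Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{SSZ} R. Schwartz, J. Solymosi and F. de Zeeuw, {\it Rational distances with rational angles}, Mathematika {\bf 58} (2012), 409--418.

\bibitem{St} A. J. Stam, {\it Some inequalities satisfied by the quantities of information of Fisher and Shannon}, Inform. Control {\bf 2} (1959), 101--112.

\bibitem{WY} E. P. Wigner and M. M. Yanase, {\it Information contents of distributions}, Proc. Nat. Acad. Sci. U.S.A. {\bf 49} (1963), 910--918.

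\end{thebibliography}

\end{document}
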